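\documentclass{amsproc}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\SN}{\mathscr{N}}
\newcommand{\SQ}{\mathscr{Q}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\rn}{\mathrm{n}}
\newcommand{\ra}{\mathrm{a}}
\newcommand{\nd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Non-vanishing on intervals of bounded length]{On the Non-vanishing of Rankin--Selberg $L$-functions at Special Points on Intervals of Bounded Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a holomorphic newform, and let $u_j$ be the Hecke--Maass cusp forms of full level, with eigenvalues $1/4+t_j^2$. The Phillips--Sarnak condition $L(1/2+it_j,Q\otimes u_j)\neq0$ is known to hold for a positive proportion of the $t_j$ with $|t_j-T|\leqslant T^{\mu}$ when $\mu>3/4$. We prove that, for large $T$, it holds for a power of $T$ many forms on every interval $|t_j-T|\leqslant A/\log T$, and we find the order of magnitude of the second moment there. On the interval $|t_j-T|\leqslant1$ we obtain an absolute positive proportion, for every large $T$ and all but boundedly many $Q$ in a given finite set, and also for every $Q$ and almost every $T$.
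\end{abstract}

\subjclass[2020]{11M41, 11F72}
\keywords{Rankin--Selberg $L$-functions, Kuznetsov formula, horocycles.}
\maketitle

\section{Introduction}

Phillips and Sarnak \cite{PS} found in 1985 that a Maass cusp form $u_j$ for $\Gamma_0(q)$, with simple eigenvalue $1/4+t_j^2$, dissolves when the group is deformed in the direction of a cusp form $Q$ of weight $4$, as soon as
\begin{equation}\label{PS}
L(s_j,Q\otimes u_j)\neq0,\qquad s_j=1/2+it_j .
\end{equation}
We study how the solutions of \eqref{PS} are spread along the spectrum. Throughout,
\begin{itemize}
\item[(i)] $u_j$ runs over an orthonormal Hecke basis of Maass cusp forms for $\mathrm{SL}_2(\mathbf Z)$;
\item[(ii)] $Q$ is a holomorphic newform of weight $2k$, any level $q$, and trivial nebentypus.
\end{itemize}
Let $\SN(T,\varPi)$ count the $j$ with $|t_j-T|\leqslant\varPi$, and let $\SN_Q(T,\varPi)$ count those that also satisfy \eqref{PS}.

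For prime $q$, Deshouillers and Iwaniec \cite{DI} produced $T^{1-\ve}$ solutions with $t_j\leqslant T$. Luo raised this to $T^{2-\ve}$ in \cite{Luo1}, and to a positive proportion in \cite{Luo3}, where he deduced the failure of the Weyl law for generic groups under a multiplicity hypothesis. Short intervals were taken up by Qi \cite{Qi1}. For square-free $q$ and a certain Euler product $\gamma(Q)$, he proved
\begin{align*}
\frac{\SN_Q(T,T^\mu)}{\SN(T,T^\mu)}&\geqslant\gamma(Q)\Big(\frac{4\mu-3}{4\mu+7}-\ve\Big),&&3/4<\mu<1,\\
\SN_Q(T,T^\mu)&\gg T^{1+\mu-\ve},&&1/3<\mu\leqslant3/4 .
\end{align*}
We know of no result for $\mu\leqslant1/3$. For the $L$-functions of degree two attached to $u_j$, short intervals are treated in \cite{BHS,Qi2}.

Our first theorem reaches intervals of length $O(1/\log T)$.

\begin{thm}\label{thm1}
There are absolute constants $A,\beta>0$ such that, for every $Q$ and all $T\geqslant T_0(Q)$,
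\[
\SN_Q(T,A/\log T)\geqslant T^{\beta}.
\]
\end{thm}

Selberg's form of the Weyl law has the error term $O(T/\log T)$. It gives $\SN(T,1)\sim T/3$ and $t_{j+1}-t_j\ll1/\log t_j$, and to our knowledge no smaller order is known for these gaps. So the interval in Theorem \ref{thm1} is, up to a constant, the shortest that is known always to contain an eigenvalue at all.

On intervals of bounded length we obtain a positive proportion.

\begin{thm}\label{thm2}
There are absolute constants $\kappa,B_0>0$ with the following property. Let $\SQ$ be a finite set of newforms and $T\geqslant T_0(\SQ)$. Then
\begin{equation}\label{prop}
\SN_Q(T,1)\geqslant\kappa\,\SN(T,1)
\end{equation}
for all $Q\in\SQ$ with at most $B_0$ exceptions.
\end{thm}

\begin{thm}\label{thm3}
For every $Q$, the inequality \eqref{prop} holds for all $T\in[K,2K]$ outside a set of measure $O_Q(K^{1-\beta})$.
\end{thm}

\begin{thm}\label{thm4}
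Let $\SQ$ be a finite set of newforms and $T\geqslant T_0(\SQ,\ve)$. The number of $j$ with $|t_j-T|\leqslant1$ for which \eqref{PS} fails for every $Q\in\SQ$ is $O_\ve(|\SQ|^{\ve-1}T)$.
\end{thm}

For prime $q$ there are $q/4+O(1)$ newforms of weight $4$. Hence, on every sufficiently high interval of length $2$, a proportion $1-O(q^{\ve-1})$ of the $u_j$ satisfy the Phillips--Sarnak condition for some deformation of $\Gamma_0(q)$.

We do not prove \eqref{prop} for every pair $(Q,T)$, and we do not remove the multiplicity hypothesis from \cite{Luo3}. The constant $\kappa$ is small, and we claim no improved proportion on long intervals.

The obstacle on short intervals is the root number. It oscillates like $t_j^{-4it_j}$, and the Weil bound does not separate it from a long Dirichlet polynomial. We avoid this in three ways.
\begin{itemize}
\item For Theorem \ref{thm1} we test the $L$-value against the middle of its own Dirichlet series. The functional equation then applies to both factors, and the root numbers cancel.
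\item For Theorems \ref{thm2} and \ref{thm4} we show that the dual sums attached to different $Q$ are nearly orthogonal, so that few of them can correlate with one function.
\item For Theorem \ref{thm3} we use Plancherel's theorem in $T$.
\end{itemize}
All three rest on an asymptotic formula with a power saving for polynomials slightly longer than $T$ (Theorem \ref{thm5}). The saving comes from van der Corput differencing along horocycles, a method due to Venkatesh \cite{Ven}. We evaluate smooth sieve weights by Fourier integrals as in \cite{GT}, and we remove the harmonic weights in the spirit of \cite{KM}.

\subsection*{Notation}
We write $e(x)=\exp(2\pi ix)$. A quantity is negligible if it is $O_B(T^{-B})$ for all $B$. Implied constants may depend on $\ve$, on the newforms and on fixed smooth functions, unless they are called absolute. Implied constants in exponents, as in $T^{O(\delta)}$, are absolute.

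\section{Theorems on the Twisted Spectral Moments}

\subsection{Definitions}
Let $a(n)=a_Q(n)$ be the normalized Hecke eigenvalues of $Q$, so that $|a(n)|\leqslant\tau(n)$. We consider pairs $(\lambda,t)$, where $t$ is real and $\lambda$ is a real sequence with $\lambda(1)=1$ and
\begin{equation}\label{Hecke}
\lambda(m)\lambda(n)=\sum_{f|(m,n)}\lambda(mn/f^2).
\end{equation}
Three kinds of pairs will occur.
\begin{itemize}
\item The cuspidal pairs $(\lambda_j,t_j)$ come from the Hecke eigenvalues of $u_j$.
\item The Eisenstein pairs are $(\tau_{it},t)$, where $\tau_{it}(n)=\sum_{bc=n}(b/c)^{it}$.
\item In the random pairs, $t$ is given and the $\lambda(p)$ are independent with the Sato--Tate law. The expectation is denoted by $\BE_t$, and $\BE_t\lambda(m)\lambda(n)=\delta(m,n)$.
\end{itemize}
To a pair we attach
\begin{gather*}
\nu_Q(n)=n^{-it}\sum_{\ell^2m=n,\ (\ell,q)=1}a(m)\lambda(m),\\
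\CL_Q(v)=\sum_n\frac{\nu_Q(n)}{n^{1/2+v}},\qquad D_Q[W]=\sum_n\frac{\nu_Q(n)}{\sqrt n}W(n).
\end{gather*}
In the cuspidal case $\CL_Q(v)=L(s_j+v,Q\otimes u_j)$, and we put $L_Q=\CL_Q(0)$. In the Eisenstein case $\CL_Q(v)=L(1/2+v,Q)L(1/2+v+2it,Q)$.

Fix a non-zero function $h_0$, non-negative on $\mathbf R$, of the form
\[
h_0(t)=\int\varphi(r)\exp(2itr)\,\nd r,\qquad\varphi\in C_c^\infty(-1,1).
\]
It can be taken strictly positive, and $t^2h_0(t)$ is of the same form. For $P\geqslant1$ put $h(t)=h_0(Pt)$.

Let $\omega_j$ be the harmonic weight, a constant multiple of $1/L(1,\mathrm{Sym}^2u_j)$; it satisfies $t_j^{-\ve}\ll\omega_j\ll t_j^\ve$ by \cite{Iw,HL}. Put
\[
\CH=\frac2{\pi^2}\int h(t-T)\,t\,\nd t\asymp\frac TP .
\]
For a function $F$ of the pair and a function $G$ of $t$, define
\[
\langle F\rangle=\frac1{\CH}\sum_j\omega_jh(t_j-T)F(\lambda_j,t_j),\qquad
\{G\}=\frac2{\pi^2\CH}\int h(t-T)G(t)\,t\,\nd t .
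\]

\subsection{Main Theorems}

\begin{thm}\label{thm5}
There is an absolute constant $0<\delta<1/100$ with the following property. Let $Q_1,Q_2$ be newforms, and let $W_1,W_2$ satisfy
\begin{equation}\label{W}
x^iW^{(i)}(x)\ll_{i,B}(1+x/T^{1+\delta})^{-B}\qquad(x\geqslant1/2)
\end{equation}
for all $i,B\geqslant0$. Let $1\leqslant P\leqslant\delta\log T$, $d\leqslant T^\delta$ and $T^{-\delta}\leqslant y\leqslant T^\delta$. Then the function $F=\lambda(d)y^{it}D_{Q_1}[W_1]\overline{D_{Q_2}[W_2]}$ satisfies
\[
\langle F\rangle=\{\BE_tF\}+O(T^{-\delta}).
\]
\end{thm}

Either polynomial may be the constant $1$, since $W$ can be chosen to select $n=1$.

\begin{thm}\label{thm6}
There is an absolute constant $A$ such that, for $T\geqslant T_0(Q)$ and $A/\log T\leqslant\varPi\leqslant T/2$,
\[
\sum_{|t_j-T|\leqslant\varPi}\omega_j|L(s_j,Q\otimes u_j)|^2\asymp T\log T\int_{T-\varPi}^{T+\varPi}|\zeta(1+2it)|^2\,\nd t .
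\]
\end{thm}

\subsection{Proof of Theorem \ref{thm1}}
Take $\varPi=A/\log T$. As $\zeta(1+2it)\gg1/\log T$, the sum in Theorem \ref{thm6} is $\gg T^{1-\ve}$. Michel and Venkatesh \cite[Theorem 1.2]{MV} proved that $L(1/2,\pi_1\otimes\pi_2)\ll_{\pi_2}C(\pi_1\otimes\pi_2)^{1/4-\delta_0}$ for an absolute $\delta_0>0$, where $C$ is the analytic conductor. With $\pi_1=u_j\otimes|\cdot|^{it_j}$, each term of the sum is $O(T^{1-4\delta_0+\ve})$. Hence there are $\gg T^{4\delta_0-\ve}$ non-zero terms.

\subsection{Comparison with Earlier Results}
The upper bound $\varPi T^{1+\ve}$ for $\varPi\geqslant1$ follows from Luo's large sieve \cite{Luo2}; see \cite{Qi1}, and \cite{Li} for higher degree. Qi \cite{Qi1} gives an asymptotic formula for a smoothed second moment when $\varPi\geqslant T^{3/4+\ve}$, and he conjectures it for $\varPi\geqslant T^\ve$. Theorem \ref{thm6} gives the conjectured order of magnitude in that whole range. The asymptotic formula remains open.

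\section{Preliminaries}

\subsection{Kuznetsov Formula and the Bessel Integral}
Let $S(m,n;c)$ be the Kloosterman sum and $\omega(t)=|\zeta(1+2it)|^{-2}$. Put
\[
g(r)=\int h(t)(1+t/T)\exp(2itr)\,\nd t .
\]
This function is supported in $[-P,P]$ and has bounded derivatives.

\begin{lem}\label{Kuz}
Let $m,n,Y,1/Y\leqslant T^{10}$ and $P\leqslant\log T$. Up to an error $O(T^{-100})$,
\begin{multline*}
\sum_j\omega_jh(t_j-T)Y^{-2it_j}\lambda_j(m)\lambda_j(n)+\frac2\pi\int\omega(t)h(t-T)Y^{-2it}\tau_{it}(m)\tau_{it}(n)\,\nd t\\
=\frac{2\delta(m,n)}{\pi^2}\int h(t-T)Y^{-2it}t\,\nd t+\frac{4T}{\pi^2}\sum_{c\leqslant T^{B}}\frac{S(m,n;c)}cI(c),
\end{multline*}
where $B$ is an absolute constant and
\[
I(c)=\int g(r)\exp(2iTr)\cos\Big(\frac{2\pi\sqrt{mn}}c\big(Y\exp(r)+Y^{-1}\exp(-r)\big)\Big)\nd r .
\]
\end{lem}

\begin{proof}
Apply the formula of \cite{Kuz} to the even function $h(t-T)Y^{-2it}+h(-t-T)Y^{2it}$. Its Bessel transform $H(x)$ is the integral of this function against $2iJ_{2it}(x)t/(\pi\cosh\pi t)$.

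Moving the contour to $\mathrm{Re}(2it)=3/4$ gives $H(x)\ll T^{O(1)}x^{3/4}$ for $x\leqslant1$. With Weil's bound, this disposes of $c>T^B$.

For the other $c$, the Mehler--Sonine integral gives
\[
H(x)=\frac4{\pi^2}\int\cos(x\cosh r)\int h(t-T)Y^{-2it}t\tanh(\pi t)\exp(2itr)\,\nd t\,\nd r .
\]
All Schwartz seminorms of $t(\tanh\pi t-1)h(t-T)$ are negligible, so $\tanh\pi t$ may be replaced by $1$, here and in the diagonal term. Now substitute $t\to t+T$ and $r\to r+\log Y$.
\end{proof}

\subsection{Approximate Functional Equations}
Put $\theta=4\pi^2/q$. For a cuspidal pair, $\CL_Q$ is entire and
\begin{equation}\label{FE}
\CL_Q(-v)=\theta^{2it-2v}\frac{\Gamma(k+v)\Gamma(k+v-2it)}{\Gamma(k-v)\Gamma(k-v+2it)}\,\overline{\CL_Q(\bar v)} .
\end{equation}
Define
\[
\epsilon_Q(t)=\theta^{2it}\frac{\Gamma(k-2it)}{\Gamma(k+2it)},\qquad\Upsilon(v)=\Big(\frac{2T}\theta\Big)^{2v}\frac{\Gamma(k+v)}{\Gamma(k-v)},\qquad\sigma=\frac1{\log T}.
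\]
Let $\Psi$ be a fixed real smooth function that vanishes near $+\infty$, with $\Psi'$ compactly supported. The weight $W_\Psi(x)=\Psi(\log x/\log T)$ has Mellin transform
\[
\Phi_\Psi(v)=-\frac1v\int\Psi'(x)T^{xv}\,\nd x,
\]
whose residue at $0$ is $\Psi(-\infty)$. Let $W^\sharp_\Psi$ be the inverse Mellin transform of $\Phi_\Psi^\sharp(v)=\Upsilon(v)\Phi_\Psi(-v)$ on $\mathrm{Re}\,v=\sigma$. Put $\Psi^\sharp(x)=\Psi(2-x)-\Psi(-\infty)$.

Repeated partial integration gives, for $\mathrm{Re}\,v=\sigma$ and $T\geqslant T_0(Q)$,
\begin{equation}\label{Phi}
\Phi_\Psi(v),\ \Phi^\sharp_\Psi(v)\ll_{B,\Psi}\log T\,(1+|v|\log T)^{-B}.
\end{equation}
The constant is independent of $Q$, because $|\Upsilon(v)|\leqslant20(1+|v|)$ on this line.

\begin{lem}\label{AFE}
Suppose that $\Psi'$ is supported in $[1-\delta,1+\delta]$.

{\rm(i)} The weights $W_\Psi$ and $W^\sharp_\Psi$ satisfy \eqref{W}. If $\Psi'$ is supported in $[1+\delta/2,1+\delta]$, then $W_\Psi^\sharp(x)\ll_B(T^{1-\delta/2}/x)^B$.

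{\rm(ii)} For $x\geqslant1$ we have $W^\sharp_\Psi(x)=\Psi^\sharp(\log x/\log T)+O(1/\log T)$.

{\rm(iii)} For a cuspidal pair with $|t-T|\leqslant T^{1/10}$,
\[
D_Q[W_\Psi]=\Psi(-\infty)L_Q+\epsilon_Q(t)\overline{D_Q[W^\sharp_\Psi]}+O(T^{-1/3}).
\]
\end{lem}

\begin{proof}
For (i), integrate on $\mathrm{Re}\,v=\sigma$ and on $\mathrm{Re}\,v=B$. For (ii), use $\Upsilon(v)=T^{2v}(1+O(|v|))$ on $\mathrm{Re}\,v=\sigma$, together with \eqref{Phi}.

For (iii), write $D_Q[W_\Psi]$ as the integral of $\CL_Q(v)\Phi_\Psi(v)/2\pi i$ over $\mathrm{Re}\,v=\sigma$. Move the line to $-\sigma$, replace $v$ by $-v$, and apply \eqref{FE}. The range $|v|>T^\ve$ is negligible. In the remaining range, Stirling's formula shows that the factor in \eqref{FE} is $\epsilon_Q(t)\Upsilon(v)(1+O(T^{\ve-9/10}))$. The convexity bound $\CL_Q(v)\ll T^{1/2+\ve}$ takes care of the error.
\end{proof}

The forms with $|t_j-T|>T^{1/10}$ contribute negligibly to all our averages, and we ignore them from now on.

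\section{Analysis for the Horocycle Integrals}

Let $G=\mathrm{SL}_2(\mathbf R)$ and $X_R=\Gamma(R)\backslash G$, with a fixed Haar measure on $G$. Put
\[
\rn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\bar\rn(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad\ra(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
The $C^1$-norm of a function on $\mathbf R\times X_R$ is the supremum of the function and of its first derivatives. Derivatives on $X_R$ are taken along a fixed basis of left-invariant vector fields. Right translation by $g$ multiplies this norm by $O(\|g\|^2)$.

Selberg's bound $3/16$ \cite{Sel} and the estimates for matrix coefficients in \cite{CHH} give, for $0<y\leqslant1$ and uniformly in $R$,
\begin{equation}\label{mix}
\int_{X_R}f_1(g\ra(y))f_2(g)\,\nd g=\frac{\int f_1\int f_2}{\mathrm{vol}(X_R)}+O\big(y^{1/5}\|f_1\|_{1,2}\|f_2\|_{1,2}\big).
\end{equation}
Here $\|\cdot\|_{1,2}$ is the $L^2$ Sobolev norm of order one.

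In the next two lemmas $\Lambda\geqslant2$, $R\leqslant\Lambda$, $\Lambda^{-1}\leqslant|\rho|\leqslant\Lambda$, and
\[
p(z)=\rn(x_0+\rho z)\,\ra(1/T)
\]
with $x_0$ real. The first lemma is Margulis's thickening argument.

\begin{lem}\label{equi}
Let $\Xi(z,g)$ be supported in $1/2\leqslant z\leqslant3$, with $C^1$-norm at most $N$. Let $\Xi_0(z)$ be its mean over $X_R$. Then
\[
\int\Xi(z,p(z))\,\nd z=\int\Xi_0(z)\,\nd z+O(N\Lambda^{3/2}T^{-1/20}).
\]
\end{lem}

\begin{proof}
Put $\varrho=T^{-1/20}$. An element $g$ within $\varrho$ of the identity is $\rn(x)b$, where $x\ll\varrho$ and $b$ is lower triangular and within $O(\varrho)$ of the identity. The element $b'=\ra(1/T)^{-1}b\,\ra(1/T)$ has the same property, and
\[
\rn(x_0+\rho z)\,g\,\ra(1/T)=p(z+x/\rho)\,b'.
\]
Hence our integral equals $\int\Xi(z,\rn(x_0+\rho z)g\ra(1/T))\,\nd z+O(N\Lambda\varrho)$.

Average over $g$ against a bump function of mass $1$ and radius $\varrho$. Modulo $\mathrm{SL}_2(\mathbf Z)$ the points $\rn(x_0+\rho z)$ lie in a fixed compact set. So the translated bump injects into $X_R$, and its Sobolev norm is $O(\varrho^{-5/2})$. That of $\Xi(z,\cdot)$ is $O(NR^{3/2})$. Now apply \eqref{mix} for each $z$.
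\end{proof}

\begin{lem}\label{vdC}
Let $F(z,g)$ have $C^1$-norm at most $\Lambda$ on $[1/2,3]\times X_R$. Let $2\leqslant S\leqslant T^{1/60}$. Let $b\in C_c^1(1,2)$ satisfy $|b|\leqslant\Lambda$ and $|b'|\leqslant\Lambda T/S^2$. Then
\[
J=\int b(z)z^{\pm2iT}F(z,p(z))\,\nd z\ll\Lambda^{4}S^{-1/3}.
\]
\end{lem}

\begin{proof}
We have $p(z+s/T)=p(z)\rn(\rho s)$. Replace $z$ by $z+s/T$ and average over $0\leqslant s\leqslant S$. This gives
\[
J=\int b(z)z^{\pm2iT}\,\frac1S\int_0^S\exp(\pm2is/z)F(z,p(z)\rn(\rho s))\,\nd s\,\nd z+O(\Lambda^2/S).
\]
Fix a smooth $\chi\geqslant0$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. By Cauchy, the square of the first term is
\[
\ll\frac{\Lambda^2}{S^2}\int_0^S\!\!\int_0^S\Big|\int\Xi_{s,s'}(z,p(z))\,\nd z\Big|\,\nd s\,\nd s',
\]
where
\[
\Xi_{s,s'}(z,g)=\chi(z)\exp(\pm2i(s-s')/z)F(z,g\rn(\rho s))\overline{F(z,g\rn(\rho s'))}.
\]
The $C^1$-norm of $\Xi_{s,s'}$ is $O(\Lambda^4S^2)$, so the error term in Lemma \ref{equi} is $O(\Lambda^6/S)$.

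The mean of $\Xi_{s,s'}$ over $X_R$ is $\chi(z)\exp(\pm2i(s-s')/z)m(z)$, with $m,m'\ll\Lambda^2$. One partial integration bounds its integral by $O(\Lambda^2/(1+|s-s'|))$. Thus $J^2\ll\Lambda^8S^{-1}\log S$.
\end{proof}

\begin{lem}\label{vec}
Let $w\in C_c^\infty[1,2]$ have bounded derivatives. There is a function $\phi$ on $\Gamma_0(q)\backslash G$, of bounded $C^1$-norm, such that for all real $x$ and $N>0$,
\[
\sum_n\frac{a(n)}{\sqrt n}w(n/N)e(nx)=\phi(\rn(x)\ra(1/N)).
\]
In particular the sum is $O(1)$, and its derivative in $x$ is $O(N)$.
\end{lem}

\begin{proof}
The lift $\widetilde Q$ of $Q$ to $G$ is bounded, and so are its derivatives. We have
\[
\widetilde Q(\rn(x)\ra(y))=\sum_n\frac{a(n)}{\sqrt n}(ny)^k\exp(-2\pi ny)e(nx).
\]
Take $\phi(g)=\int\widetilde Q(g\rn(\xi))\psi(\xi)\,\nd\xi$, where $\psi$ is the Schwartz function with $\int\psi(\xi)e(\eta\xi)\,\nd\xi=w(\eta)\eta^{-k}\exp(2\pi\eta)$.
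\end{proof}

\section{The Twisted Second Moment}

In this section we prove Theorem \ref{thm5}. We write $a_i$ and $q_i$ for the coefficients and the level of $Q_i$. We shall choose a small absolute constant $\eta$, and then $\delta$ small in terms of $\eta$.

\subsection{Application of Kuznetsov Formula}
By \eqref{Hecke}, the function $F$ equals
\[
\sum_{\ell_1,\ell_2}\frac1{\ell_1\ell_2}\sum_{f|d}\ \sum_{\substack{m_1,m_2\\f|m_1}}\frac{a_1(m_1)a_2(m_2)}{\sqrt{m_1m_2}}W_1(\ell_1^2m_1)\overline{W_2(\ell_2^2m_2)}\,Y^{-2it}\lambda(um_1)\lambda(m_2),
\]
where $(\ell_i,q_i)=1$, $u=d/f^2$ and $Y=(\ell_1/\ell_2)\sqrt{m_1/(ym_2)}$. The terms with $\ell_i^2m_i>T^{1+2\delta}$ are negligible. We apply Lemma \ref{Kuz} to the others. The diagonal terms give $\CH\{\BE_tF\}$.

For an Eisenstein pair with $t\asymp T$, a dyadic partition and Mellin inversion give $D_Q[W]\ll T^{1/3+\ve}$. Here we use the bound $L(1/2+it,Q)\ll(1+|t|)^{1/3+\ve}$ of \cite{BMN}. So the Eisenstein contribution is $O(T^{2/3+\ve})$.

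It remains to show that the off-diagonal contribution is $O(T^{1-2\delta})$.

\subsection{Initial Reductions}
Put $\varkappa=\ell_1/(\ell_2\sqrt{uy})$. The cosine in $I(c)$ is the mean of the two exponentials
\[
e\Big(\frac{um_1Z+m_2/Z}c\Big),\qquad Z=\pm\varkappa\exp(r).
\]
By a smooth dyadic partition we may insert weights $w_i(m_i/N_i)$ as in Lemma \ref{vec}, which absorb $W_1$ and $\overline{W}_2$.

Both $um_1|Z|$ and $m_2/|Z|$ are at most $T^{1+O(\delta)}/(\ell_1\ell_2)$. Partial integration in $r$ shows that $I(c)$ is negligible unless one of them is $\gg cT$. We may therefore assume
\begin{equation}\label{ranges}
c\,\ell_1\ell_2\leqslant T^{O(\delta)},\qquad\max(N_1,N_2)=T^{1+O(\delta)}.
\end{equation}

Open the Kloosterman sum as a sum over $\alpha\bar\alpha\equiv1\ (\mathrm{mod}\ c)$. Detect $f|m_1$ by the characters $e(lm_1/f)$. Cut the $r$-integral smoothly into $O(\log T)$ pieces, on each of which $Z=Z_0z$ with $1<z<2$ and $|Z_0|=T^{O(\delta)}$.

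The off-diagonal contribution is then at most $T^{1+O(\delta)}$ times the largest of the integrals
\[
J=\int b_0(z)z^{2iT}S_1\Big(\frac lf+u\,\frac{\alpha+Z}c\Big)S_2\Big(\frac{\bar\alpha+1/Z}c\Big)\nd z .
\]
Here $b_0\in C_c^\infty(1,2)$, with $b_0,b_0'\ll1$, and
\[
S_i(x)=\sum_m\frac{a_i(m)}{\sqrt m}w_i(m/N_i)e(mx).
\]

Put $x=(\alpha+Z)/c$ and $p(z)=\rn(x)\ra(1/T)$, so that $\rho=Z_0/c$. Put $\xi=\rn(l/f)\ra(u)$. By Lemma \ref{vec},
\begin{equation}\label{S1}
S_1(l/f+ux)=F_1(p(z)),\qquad F_1(g)=\phi_1\big(\xi g\,\ra(T/(uN_1))\big).
\end{equation}
The matrix $\xi$ is proportional to an integral matrix of determinant $df^2$. Hence $F_1$ is invariant on the left under $\Gamma(q_1df^2)$.

\subsection{The Unbalanced Case}
Suppose that $N_2\leqslant T^{1-\eta}$. Then $N_1=T^{1+O(\delta)}$ by \eqref{ranges}, so $F_1$ has $C^1$-norm at most $T^{O(\delta)}$. The function $b=b_0S_2$ is bounded, and $b'\ll T^{1-\eta+O(\delta)}$. Lemma \ref{vdC}, with $\Lambda=T^{O(\delta)}$ and $S=T^{\eta/2}$, yields
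\begin{equation}\label{unb}
J\ll T^{-\eta/6+O(\delta)}.
\end{equation}
If $N_1\leqslant T^{1-\eta}$, substitute $z\to2/z$ and exchange the roles of $S_1$ and $S_2$. The same bound follows.

\subsection{The Balanced Case}
Suppose that $N_1,N_2>T^{1-\eta}$. Now both factors oscillate rapidly, but modularity puts them on a single horocycle. Choose
\[
\gamma=\begin{pmatrix}-\bar\alpha&*\\c&-\alpha\end{pmatrix}\in\mathrm{SL}_2(\mathbf Z).
\]
Then $cx-\alpha=Z$ and $\gamma x=-(\bar\alpha+1/Z)/c$. A matrix multiplication gives
\[
\rn(\gamma x)\ra(1/N_2)=\pm\gamma\,p(z)\,g_z,\qquad g_z=\bar\rn\Big(-\frac c{TZ}\Big)\ra\Big(\frac{TZ^2}{N_2}\Big).
\]
Let $\phi_2$ be attached to $Q_2$ and $\overline w_2$ by Lemma \ref{vec}. As $a_2(m)$ is real,
\[
S_2\big((\bar\alpha+1/Z)/c\big)=\overline{\phi_2(\gamma\,p(z)g_z)}.
\]
Together with \eqref{S1}, this shows that $J$ is the integral of Lemma \ref{vdC} with $b=b_0$ and
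\[
F(z,g)=F_1(g)\,\overline{\phi_2(\gamma gg_z)}.
\]
Since $\Gamma(q_2)$ is normal in $\mathrm{SL}_2(\mathbf Z)$, we may take $R=q_1q_2df^2$. The entries of $g_z$ and their derivatives are at most $T^{O(\eta)}$, so we may take $\Lambda=T^{O(\eta)}$. With $S=T^{1/60}$ we obtain
\begin{equation}\label{bal}
J\ll T^{-1/180+O(\eta)}.
\end{equation}

\subsection{Conclusion}
Fix $\eta\leqslant1/30$ so small that the exponent in \eqref{bal} is at most $-1/200$. For $\delta$ small enough, \eqref{unb} and \eqref{bal} bound the off-diagonal contribution by $O(T^{1-2\delta})$. This proves Theorem \ref{thm5}.

\section{Moments with no Twist}

From now on $\Psi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1+\delta/2]$ and to $0$ on $[1+\delta,\infty)$. We write
\[
A_Q=D_Q[W_\Psi],\qquad A_Q^\sharp=D_Q[W^\sharp_\Psi].
\]
By Lemma \ref{AFE},
\begin{equation}\label{LA}
L_Q=A_Q-\epsilon_Q\overline{A^\sharp_Q}+O(T^{-1/3}).
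\end{equation}
In this section we prove Theorem \ref{thm6}, and we take $P=\delta\log T$.

\subsection{Asymptotic for the Diagonal Sum}
Let $\zeta_q$ be the zeta function without its Euler factors at $q$. Define $c_Q>0$ by $\sum_{m\leqslant x}a(m)^2/m\sim c_Q\log x$, and put
\[
\mathcal Z=c_Q|\zeta_q(1+2iT)|^2\log T .
\]
Let $W_1,W_2$ be weights of the form $W$ or $W^\sharp$ in Lemma \ref{AFE}. Let $\Phi_i$ be their Mellin transforms, and let $\Psi_i$ be the corresponding functions $\Psi$ or $\Psi^\sharp$. We claim that
\begin{equation}\label{diag}
\big\langle D_Q[W_1]\overline{D_Q[W_2]}\big\rangle=\mathcal Z\Big(\int_0^\infty\Psi_1\Psi_2\,\nd x+o(1)\Big).
\end{equation}

The expectation in Theorem \ref{thm5} is $\sum_ma(m)^2m^{-1}\mathcal W_1(m)\overline{\mathcal W_2(m)}$, where
\[
\mathcal W_i(m)=\sum_{(\ell,q)=1}\frac{W_i(\ell^2m)}{\ell^{1+2it}}=\frac1{2\pi i}\int_{(\sigma)}\zeta_q(1+2it+2v)\Phi_i(v)m^{-v}\,\nd v .
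\]
The terms with $m>T^2$ are negligible. By Vinogradov's estimates \cite[Chapter VI]{Tit}, we have $\zeta'/\zeta(s)\ll\log^{3/4}T$ for $\mathrm{Re}\,s\geqslant1$ and $\mathrm{Im}\,s\asymp T$. Therefore
\begin{equation}\label{zeta}
\zeta_q(1+2it+2v)=\zeta_q(1+2iT)(1+o(1))
\end{equation}
if $\mathrm{Re}\,v\geqslant0$ and $|t-T|,|v|\leqslant\log^{-7/8}T$.

The other $t$ and $v$ contribute $O(\log^{-B}T)$, by the decay of $h$ and by \eqref{Phi}, while $\zeta_q(1+2iT)\gg1/\log T$. So we may replace $\mathcal W_i(m)$ by $\zeta_q(1+2iT)(\Psi_i(\log m/\log T)+o(1))$. Partial summation gives \eqref{diag}.

\subsection{The Two Bounds}
From \eqref{LA} and \eqref{diag} we get, for large $T$ and for each choice of $h_0$,
\begin{equation}\label{upper}
\langle|L_Q|^2\rangle\leqslant5\mathcal Z .
\end{equation}

Fix a non-zero smooth $b\geqslant0$ supported in $[1-\delta/2,1+\delta/2]$. Put $D=D_Q[W_b]$ and $D^\sharp=D_Q[W_b^\sharp]$. Lemma \ref{AFE} gives $D=\epsilon_Q\overline{D^\sharp}+O(T^{-1/3})$. Since $|\epsilon_Q|=1$, it follows from \eqref{LA} that
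\[
\langle L_Q\overline D\rangle=\langle A_Q\overline D\rangle-\big\langle D^\sharp\overline{A_Q^\sharp}\big\rangle+O(T^{-1/4}).
\]
No root number is left. We have $\Psi b=b$ and $\Psi^\sharp b^\sharp=0$, so by \eqref{diag} the right side is $\mathcal Z(\int b+o(1))$. Also $\langle|D|^2\rangle\sim\mathcal Z\int b^2$. By Cauchy,
\begin{equation}\label{lower}
\langle|L_Q|^2\rangle\geqslant c_1\mathcal Z
\end{equation}
for large $T$, with an absolute $c_1>0$.

\subsection{Removal of the Smooth Weight}
Take $h_0$ strictly positive. The bound \eqref{upper} for the test function $t^2h_0(t)$ gives
\[
\langle P^2(t-T)^2|L_Q|^2\rangle\leqslant c_2\mathcal Z
\]
with $c_2$ absolute. Hence, for a large absolute constant $A_0$, the range $|t_j-T|>A_0/\log T$ accounts for at most $c_1\mathcal Z/2$ in \eqref{lower}. With \eqref{upper}, this shows that
\[
\sum_{|t_j-T|\leqslant A_0/\log T}\omega_j|L_Q|^2\asymp T|\zeta(1+2iT)|^2 .
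\]
Put $A=2A_0$. An interval as in Theorem \ref{thm6} can be covered by such intervals with bounded overlap, and a fixed fraction of it can be filled evenly with disjoint ones. In view of \eqref{zeta}, the theorem follows.

\section{The Mollified Moments}

In the rest of the paper $h_0$ is strictly positive and $P$ is a constant.

\subsection{Setup}
Define $\mu_Q(m)$ by $1/\CL_Q(v)=\sum\mu_Q(m)m^{-1/2-v}$. The Euler product shows that $m^{it}\mu_Q(m)$ is a linear combination of the $\lambda(d)$ with $d|m$, and that the absolute values of the coefficients add up to $O(m^\ve)$. The same is true of $m^{it}\nu_Q(m)$.

Put $\Delta=\delta/10$. Fix a real smooth $\psi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\Delta,\infty)$. Define
\[
M_Q=\sum_m\frac{\mu_Q(m)}{\sqrt m}W_\psi(m),\qquad U_Q=A_QM_Q,\qquad V_Q=-\epsilon_Q\overline{A_Q^\sharp}M_Q .
\]
As $M_Q\ll T^{\Delta+\ve}$, it follows from \eqref{LA} that
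\begin{equation}\label{UV}
L_QM_Q=U_Q+V_Q+O(T^{-1/4}).
\end{equation}

\begin{lem}\label{moll}
There is an absolute constant $C_0$, independent of $P$, such that for distinct newforms $Q,Q'$ and $T\to\infty$,
\begin{gather}
\langle|U_Q|^2\rangle,\ \langle|V_Q|^2\rangle\leqslant C_0+o(1),\label{m1}\\
\langle U_Q\rangle,\ \langle U_Q\overline{U}_{Q'}\rangle=1+o(1),\label{m2}\\
\langle V_Q\overline{V}_{Q'}\rangle=o(1).\label{m3}
\end{gather}
\end{lem}

\subsection{Proof of Lemma \ref{moll}}
By Stirling's formula,
\[
\epsilon_Q(t)\overline{\epsilon_{Q'}(t)}=\pm(q'/q)^{2it}(1+O(1/T)).
\]
Apart from this factor, the products to be averaged have the shape
\[
F=D_{Q_1}[W_1]M_{Q_3}\overline{D_{Q_2}[W_2]M_{Q_4}}.
\]
For $\langle U_Q\rangle$ the conjugated factor is omitted, and it is to be omitted in all that follows. In \eqref{m1} and \eqref{m2} we have $(Q_3,Q_4)=(Q_1,Q_2)$, which we call the direct case. In \eqref{m3} we have $(Q_3,Q_4)=(Q_2,Q_1)$ and $Q_1\neq Q_2$, which we call the crossed case.

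The product $M_{Q_3}\overline M_{Q_4}$ is a combination of terms $\lambda(d)y^{it}$ with $d,y^{\pm1}\leqslant T^{2\Delta}$, whose coefficients have total size $O(T^{\Delta+\ve})$. By Theorem \ref{thm5}, each average may be replaced by that of $\BE_tF$, with an error $o(1)$.

\subsubsection{The Euler Product}
Mellin inversion gives
\begin{equation}\label{four}
\BE_tF=\frac1{(2\pi i)^4}\int_{(\sigma)^4}Z_t(\bv)\,\Phi_1(v_1)\Phi_2(v_2)\Phi_\psi(v_3)\Phi_\psi(v_4)\,\nd\bv .
\end{equation}
Here $Z_t=\prod_pZ_p$, and in terms of the local factors of $\CL$,
\[
Z_p(\bv)=\BE_t\bigg[\frac{\CL_{Q_1,p}(v_1)}{\CL_{Q_3,p}(v_3)}\cdot\frac{\overline{\CL_{Q_2,p}(\bar v_2)}}{\overline{\CL_{Q_4,p}(\bar v_4)}}\bigg].
\]
With $z=p^{-it}$ we have
\begin{equation}\label{log}
\log\CL_{Q,p}(v)=\frac{a(p)\lambda(p)z}{p^{1/2+v}}+\frac{\vartheta_pz^2}{p^{1+2v}}+O(p^{-3/2}),
\end{equation}
where $\vartheta_p$ is real, bounded, and independent of $t$ and $v$.

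The symmetry $\lambda(p)\to-\lambda(p)$ removes the terms of odd degree from $Z_p$. So the Dirichlet series $Z_t$ converges absolutely for $\mathrm{Re}\,v_i>0$, which justifies \eqref{four}. On our contours,
\[
Z_p(\bv)=1+O(p^{-1-2\sigma}),\qquad Z_p(\bv)=Z_p(0)+O\big(\min(1,|\bv|\log p)/p\big).
\]
These constants are absolute, by Deligne's bound.

In the direct case $Z_p(0)=1$. In the crossed case $Z_p(0)$ is the expectation of $\exp(2i\,\mathrm{Im}\log(\CL_{Q_1,p}(0)/\CL_{Q_2,p}(0)))$, so \eqref{log} gives
\[
|Z_p(0)|=1-2(a_1(p)-a_2(p))^2\sin^2(t\log p)/p+O(p^{-3/2}).
\]
Multiply over $p\leqslant T$ and over $p>T$, and use Mertens's estimates. With absolute constants we obtain
\begin{equation}\label{Z}
Z_t(\bv)\ll(2+|\bv|\log T)^{O(1)}\exp(-E(t)).
\end{equation}
Here $E=0$ in the direct case, while in the crossed case
\[
E(t)=\sum_{p\leqslant T}\frac{(a_1(p)-a_2(p))^2}p\big(1-\cos(2t\log p)\big).
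\]
Now \eqref{m1} follows from \eqref{Phi}, \eqref{four} and \eqref{Z}.

\subsubsection{Two Facts on Primes}
First, let $0<\xi\leqslant1$ and $c_p\ll\min(1,\xi\log p)$, with $\sum|c_p|/p$ finite. Then
\begin{equation}\label{Gal}
\int h(t-T)\Big|\sum_p\frac{c_p}{p^{1+2it}}\Big|^2\nd t\ll\sum_p\frac{\min(1,\xi\log p)^2}{p\log p}\ll\xi .
\end{equation}
Indeed, the Fourier transform of $h$ has bounded support, so only pairs $p'\asymp p$ contribute, and $\sum_{p'\asymp p}1/p'\ll1/\log p$.

Second, $L(s,Q_1\otimes Q_2)$ has a simple pole at $s=1$ if $Q_1=Q_2$, and is regular and non-zero there otherwise \cite[Chapter 5]{IK}. Hence, for $Q_1\neq Q_2$, the series $\sum(a_1(p)-a_2(p))^2/p$ diverges. Also $\sum a_1(p)a_2(p)p^{-1-w}$ has a finite limit as $w\to0$ in $\mathrm{Re}\,w>0$.

\subsubsection{The Crossed Case}
The non-oscillating part of $E(t)$ tends to infinity. Its oscillating part is bounded in mean square, by \eqref{Gal} with $\xi=1$. So $E(t)\to\infty$ in measure with respect to $h(t-T)\nd t$. As $E\geqslant0$, we get $\{\exp(-E)\}\to0$. Then \eqref{Phi}, \eqref{four} and \eqref{Z} give \eqref{m3}.

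\subsubsection{The Direct Case}
Keep $\bv\log T$ fixed. By \eqref{log},
\[
\log Z_t=\sum_p\frac{a_1(p)a_2(p)}p(p^{-v_1}-p^{-v_3})(p^{-v_2}-p^{-v_4})+\sum_p\frac{c_pp^{-2it}+c_p'p^{2it}}p+o(1),
\]
where $c_p,c_p'\ll\min(1,|\bv|\log p)p^{-\sigma}$ do not depend on $t$. The remainder is $o(1)$ because its $p$-th term is $O(\min(p^{-3/2},|\bv|\log p))$.

The first sum is absent for $\langle U_Q\rangle$, and it tends to $0$ when $Q_1\neq Q_2$. The second tends to $0$ in mean square, by \eqref{Gal}. Thus $Z_t(\bv)\to1$ in measure.

By \eqref{Phi} and \eqref{Z}, dominated convergence applies to \eqref{four}, averaged over $t$. The limit is a product of factors $W_\Psi(1)=W_\psi(1)=1$. This proves \eqref{m2}. \qed

\subsection{Removal of the Harmonic Weight}

\begin{lem}\label{harm}
For every integer $r$ we have $\sum_j\omega_j^rh(t_j-T)\ll_rT$.
\end{lem}

\begin{proof}
The lifts $\mathrm{Sym}^2u_j$ are distinct cusp forms on $\mathrm{GL}_3$, of conductor $O(t_j^2)$. By \cite{TZ}, the $L$-functions of the cusp forms on $\mathrm{GL}_3$ with conductor at most $C$ have altogether $O((CH)^{c(1-\alpha)})$ zeros in $\mathrm{Re}\,s\geqslant\alpha$, $|\mathrm{Im}\,s|\leqslant H$, with $c$ absolute.

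So there is an absolute $\eta_0>0$ such that, for all but $O(T^{1/10})$ of the $t_j\leqslant2T$, the function $L(s,\mathrm{Sym}^2u_j)$ has no zero in $\mathrm{Re}\,s\geqslant1-2\eta_0$, $|\mathrm{Im}\,s|\leqslant\log^3T$. For these forms, the Borel--Carath\'eodory and three circles theorems give $L(s,\mathrm{Sym}^2u_j)^{\pm1}\ll T^\ve$ in $\mathrm{Re}\,s\geqslant1-\eta_0$, $|\mathrm{Im}\,s|\leqslant\log^2T$.

Let $\varrho(n)$ be the coefficients of $L(s,\mathrm{Sym}^2u_j)^{1-r}$, and put $x=T^{\delta/3}$. A contour shift gives
\[
L(1,\mathrm{Sym}^2u_j)^{1-r}=\sum_{n\leqslant x\log^2T}\frac{\varrho(n)}n\exp(-n/x)+O(T^\ve x^{-\eta_0}).
\]
Each $\varrho(n)$ is a combination of the $\lambda(d)$ with $d|n^2$, whose coefficients have total size $O(n^\ve)$. The excluded forms contribute $o(T)$ to the weighted sum of either side.

By Theorem \ref{thm5}, the average of the right side is at most $\sum|\BE_t\varrho(n)|/n+o(1)$. This is bounded, since $\BE_t\varrho$ is multiplicative and vanishes at the primes.
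\end{proof}

\subsection{Conclusion}\label{concl}
Suppose that
\begin{equation}\label{good}
|\langle V_Q\rangle|\leqslant1/2 .
\end{equation}
By \eqref{UV} and Lemma \ref{moll},
\[
|\langle L_QM_Q\rangle|\geqslant1/2-o(1),\qquad\langle|L_QM_Q|^2\rangle\leqslant4C_0+o(1).
\]
By Cauchy, the forms with $L_Q\neq0$ have mass at least $1/(17C_0)$ for the average $\langle\,\cdot\,\rangle$.

Theorem \ref{thm5} for the test function $t^2h_0(t)$ gives $\langle(t-T)^2\rangle\ll P^{-2}$. Fix $P$ so large that the forms with $|t_j-T|>1$ have mass at most $1/(34C_0)$. Cauchy's inequality then yields
\[
\Big(\frac{\CH}{34C_0}\Big)^2\leqslant\SN_Q(T,1)\sum_j\omega_j^2h(t_j-T)^2 .
\]
By Lemma \ref{harm}, we conclude that \eqref{good} implies \eqref{prop} for large $T$, with an absolute $\kappa$.

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{m1} and \eqref{m3}, the Gram matrix of the functions $V_Q$, $Q\in\SQ$, has norm at most $C_0+o(1)$. Bessel's inequality for the constant function $1$ gives
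\[
\sum_{Q\in\SQ}|\langle V_Q\rangle|^2\leqslant C_0+o(1).
\]
So \eqref{good} fails for at most $4C_0+1$ forms $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
By Lemma \ref{moll}, each of the families $(U_Q-1)$ and $(V_Q)$ is asymptotically orthogonal, with absolutely bounded norms. Hence, with an absolute constant,
\[
\Big\langle\Big|\sum_{Q\in\SQ}(L_QM_Q-1)\Big|^2\Big\rangle\ll|\SQ| .
\]
Let $\mathscr E$ be the set of $j$ counted in the theorem. On $\mathscr E$ the inner sum equals $-|\SQ|$, so $\sum_{\mathscr E}\omega_j\ll T/|\SQ|$. By H\"older and Lemma \ref{harm}, for every integer $r\geqslant2$,
\[
|\mathscr E|\leqslant\Big(\sum_{\mathscr E}\omega_j\Big)^{1-1/r}\Big(\sum_{\mathscr E}\omega_j^{1-r}\Big)^{1/r}\ll_r|\SQ|^{1/r-1}T .\qedhere
\]
\end{proof}

\section{The Dual Sum on Average}

By \S\ref{concl} and Chebyshev's inequality, Theorem \ref{thm3} follows from the next lemma.

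\begin{lem}
We have $\int_K^{2K}|\langle V_Q\rangle|^2\,\nd T\ll K^{1-\delta/4}$.
\end{lem}

\begin{proof}
Write $\|\cdot\|$ for the norm of $L^2(K,2K)$. Expand $\overline{A_Q^\sharp}M_Q$ by \eqref{Hecke}. The weights $W_\Psi^\sharp$ and $W_\psi$ depend on $T$, but they are bounded and independent of $j$. By Lemma \ref{AFE}(i) and Minkowski's inequality, up to a negligible error,
\begin{equation}\label{Mink}
\|\langle V_Q\rangle\|\ll K^{\ve-1}\sum_{n\leqslant K^{1-\delta/2+\ve}}\ \sum_{m\leqslant(2K)^\Delta}\frac1{\sqrt{nm}}\max_{d|nm}\|\mathscr D\|,
\end{equation}
where
\[
\mathscr D(T)=\sum_j\omega_jh(t_j-T)\epsilon_Q(t_j)(n/m)^{it_j}\lambda_j(d).
\]
We shall prove that $\|\mathscr D\|\ll K^{1+\ve}\sqrt m$.

Put $Y=(4T^2/\theta)\sqrt{m/n}$. By Stirling's formula, for $|t-T|\leqslant T^{1/10}$,
\[
\epsilon_Q(t)(n/m)^{it}=\epsilon'\,Y^{-2it}\big(1+O((1+|t-T|)^2/T)\big),
\]
where $|\epsilon'|=1$ and $\epsilon'$ is independent of $t$. As $\lambda_j(d)\ll d^{1/4}$, the error contributes $O(K^{1/4+\ve})$ to $\mathscr D$.

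Apply Lemma \ref{Kuz} to the pair $(d,1)$. The diagonal term vanishes because $\log Y>P$. The Eisenstein term is $O(K^\ve)$. Since $\sqrt d/Y\ll1/K$, Weil's bound allows us to drop the term $Y^{-1}\exp(-r)$ from the cosine, with total error $O(1)$.

Put $\xi=(4K^2/\theta)\sqrt{dm/n}$ and $C=\xi/K$, so that $C\ll Km$. Partial integration shows that only $c\asymp C$ contribute. After the substitution $r\to r-2\log(T/K)$ we arrive at
\[
\mathscr D(T)\ll K\Big|\int g\big(r-2\log(T/K)\big)\exp(2iTr)\mathscr O(r)\,\nd r\Big|+K^{1/4+\ve},
\]
where
\[
\mathscr O(r)=\sum_{c\asymp C}\frac{S(d,1;c)}c\cos\big(2\pi\xi\exp(r)/c\big)
\]
does not depend on $T$.

We have $g=g_0+g_1/T$ with fixed $g_0,g_1\in C_c^\infty[-P,P]$, so the integral is over $|r|\leqslant P+2$. Separate $r$ from $\log(T/K)$ by Fourier inversion of $g_0$ and $g_1$. Plancherel's theorem then gives
\[
\|\mathscr D\|^2\ll K^2\int_{|r|\leqslant P+2}|\mathscr O(r)|^2\,\nd r+K^{3/2+\ve}.
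\]
The frequencies $\xi/c$ are spaced by $\gg K/C$. By the mean value theorem for exponential sums in the variable $\exp(r)$, and by Weil's bound, the last integral is
\[
\ll\Big(1+\frac CK\Big)\sum_{c\asymp C}\frac{S(d,1;c)^2}{c^2}\ll mK^\ve .
\]
This proves the bound for $\|\mathscr D\|$. Inserting it into \eqref{Mink}, we get $\|\langle V_Q\rangle\|\ll K^{1/2-\delta/4+\Delta+\ve}$. The lemma follows since $\Delta=\delta/10$.
\end{proof}

\end{document}
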